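# POINTS OF LOW DEGREE ON FERMAT CURVES OF PRIME POWER EXPONENT

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper proves Fermat's Last Theorem for the exponent $p^k$ over number fields whose degree may grow like a power of the exponent. Here $p$ is any odd prime, regular or not.

Let $N>1$ be a power of $p$ and let $F_N$ be the curve $X^N+Y^N+Z^N=0$. Call a point of $F_N$ *trivial* if $XYZ=0$ or if its coordinates can be taken to be roots of unity. Our main result is:

**Theorem 1.** – *For every odd prime $p$ there is a constant $c>0$ with the following property. Let $K$ be a number field of degree $n$, no subfield of which has a group of automorphisms isomorphic to $S_3$. Assume that one of the following holds:*

*(i) $n\le c\sqrt N$;*

*(ii) $p$ is at most tamely ramified in $K$ and $n\le cN/\log N$;*

*(iii) $p$ is unramified in $K$ and $n\le cN$.*

*Then every point of $F_N(K)$ is trivial.*

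The condition on subfields holds if $6\nmid n$, if $K$ is abelian, or if $K$ has no subfields other than $\mathbf Q$ and $K$. In particular, the degree of a non-trivial point of $F_N$ is either divisible by $6$ or larger than $c\sqrt N$. There are non-trivial points of odd degree at most $N$, such as $(1:2:-\sqrt[N]{1+2^N})$.

Theorem 1 follows from a statement which needs no condition on subfields. Let $e$ be the largest ramification index of $K$ above $p$. Let $w$ be the largest order of a $p$-power root of unity in a $p$-adic completion of $K$.

**Theorem 2.** – *For every odd prime $p$ there is a constant $c>0$ with the following property. If $nw+e\log N\le cN$ and $(X:Y:Z)\in F_N(K)$ satisfies $XYZ\neq0$, then the set of conjugates of $(X^N:Y^N:Z^N)$ is stable under all permutations of the coordinates.*

Debarre and Klassen ([DK]) deduced from a theorem of Faltings that, for $N\ge7$, the curve $F_N$ has finitely many points of degree at most $N-2$. They asked what these points are. The published answers, complete or partial, concern individual small exponents ([GR], [KT], [Tz], [Kh]; see the survey [KS]). The modular method ([FS]) treats large prime exponents over a suitable fixed field. For fixed $n$, the theorem of [DK] and a height argument show that all points of degree at most $n$ on $F_{p^k}$ are trivial for $k$ large, but they do not say how large. We know of no published lower bound for the degree that grows at a specified rate with the exponent.

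The proof uses Chabauty's method. McCallum ([Mc]) obtained differentials that annihilate the Mordell–Weil group of a Fermat Jacobian by descent, and so reproved the second case of Fermat's Last Theorem for regular primes. For irregular primes the class group obstructs this descent. Our main point (§3) is that in the tower of exponents $p^k$ the relevant obstruction has *bounded exponent*, although the class groups do not. We obtain annihilating differentials that can be computed to any prescribed precision on large $p$-adic discs.

Several ideas are borrowed. The limit of the Tate modules of the Fermat tower was studied by Ihara ([Ih]). Soulé's theorem and Iwasawa modules were brought into Chabauty's method by Kim ([Ki]) and Coates–Kim ([CK]). Dividing a point by a power of $p$ before applying descent is a device of Poonen–Stoll ([PS]) and Stoll ([St]). The calculations of §4 are a form of Kummer's congruences.

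## 2. Notation

The odd prime $p$ is fixed, and the words "constant" and "large" refer to $p$ alone. The letters $N$, $M$, $q$ denote powers of $p$. We fix an embedding $\overline{\mathbf Q}\subset\overline{\mathbf Q}_p$, with $|p|=1/p$. We also fix compatible primitive $N$-th roots of unity $\zeta_N$ and a primitive sixth root of unity $\eta$.

Put $\tau=1+N/p$. Define $\chi:\mathbf Q_p(\zeta_N)^\times\to\mathbf Z/N$ by writing the Hilbert symbol as $(1-\zeta_N,u)=\zeta_N^{\chi(u)}$.

The *base points* of $F_N$ are the three rational points with $XYZ=0$ and, if $p\ne3$, the two points $(1:\rho:\rho^2)$ with $\rho$ of order $3$. When $p=3$, everything that refers to the last two is to be omitted.

For $p\le q\le N$, let $C_{N,q}$ be the smooth projective curve with equation
$$x^N+y^q=1 .$$
Let $J_{N,q}$ be its Jacobian and $T_{N,q}$ its $p$-adic Tate module. The curve $F_N$ maps onto $C_{N,q}$ by
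$$x=-X/Z,\qquad y=(-Y/Z)^{N/q},$$
so $J_{N,q}$ has good reduction outside $p$. The base points lie over $x=0,1,\infty,\eta,\eta^{-1}$. For $\alpha\in\mu_N$ we write $[\alpha]$ for the point $(\alpha,0)$. We denote by $A$ and $B$ the automorphisms that multiply $x$ by $\zeta_N$ and $y$ by $\zeta_q$ respectively.

## 3. Soulé's theorem

This section is devoted to the following result. It is essential that $c_0$ depends on neither $N$ nor $q$.

**Proposition 1.** – *There is a constant integer $c_0\ge 0$ such that the following holds for $N$ large and $p\le q\le N$. Let $\alpha$ be a primitive $N$-th root of unity and let $\varphi=(x-\alpha)/(x-\alpha^\tau)$. Then there is a holomorphic differential $\omega$ on $C_{N,q}$, defined over $\mathbf Q_p$, such that:*

*(i) $\int_\Delta\omega=0$ for every $\mathbf Q$-rational divisor $\Delta$ of degree $0$;*

*(ii) $\int_\Delta\omega\equiv p^{c_0}\chi(\varphi(\Delta))\pmod{q\mathbf Z_p}$ for every $\mathbf Q_p$-rational divisor $\Delta$ of degree $0$ disjoint from the divisor of $\varphi$.*

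For a number field $k$, let $H^i(k,\cdot)$ be the cohomology of the Galois group of its maximal extension unramified outside $p\infty$. Put
$$\Lambda_0=\mathbf Z_p[[A-1]]\subset\Lambda=\mathbf Z_p[[A-1,B-1]].$$
The group $\Gamma=\mathrm{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q)$ acts on these rings by raising $A$ and $B$ to the cyclotomic character. Let $I$ be the ideal $(A-1)\Lambda_0$, and let $\gamma$ be a topological generator of $\mathrm{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q(\zeta_p))$.

Let $W$ be an inverse limit of finite $\Lambda$-modules $W_j$ with semilinear Galois actions unramified outside $p$. Its Iwasawa cohomology is
$$H^i_\infty(W)=\varprojlim_j\varprojlim_M H^i(\mathbf Q(\zeta_M),W_j),$$
the inner limit being taken with respect to corestriction. For given $j$ and all sufficiently large $M$, the action of $\Lambda$ on $W_j$ commutes with the Galois group of $\mathbf Q(\zeta_M)$. Hence $H^i_\infty(W)$ is a compact $\Lambda$-module with a semilinear action of $\Gamma$. It is functorial for continuous $\Lambda$-linear maps that commute with the Galois group of $\mathbf Q(\mu_{p^\infty})$.

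There are long exact sequences, and $H^3_\infty=0$. Put $E=H^2_\infty(\mathbf Z_p)$. If the Galois action on $W$ factors through $\Gamma$, right exactness gives $H^2_\infty(W)=E\,\widehat\otimes\, W$. We use:

**Theorem** (Ferrero–Washington, [FW]; Soulé, [So]) – *The $\mathbf Z_p$-module $E$ is finitely generated. For $i\ge1$ and $M\ge p$, the group $H^2(\mathbf Q(\zeta_M),\mathbf Z_p(i))$ is finite.*

The latter group is the module of coinvariants of $E(i)$ under $\mathrm{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q(\zeta_M))$. For $i=1$ it is the $p$-part of the class group, and $E(1)$ is the limit of these groups.

Let $\Phi_N\in\Lambda_0$ be the $N$-th cyclotomic polynomial in $A$. For a finitely generated $\Lambda_0$-module $W$, put $W_N=W/\Phi_NW$, and let $W[\Phi_N]$ be the kernel of $\Phi_N$ on $W$. Say that a family of groups indexed by $N$ is *bounded* if one power of $p$ kills all of them for $N$ large. If $W$ has a semilinear action of $\Gamma$, call $W$ *negligible* if the groups $W_N/(\gamma-1)W_N$ are bounded.

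(3.1) *The groups $W[\Phi_N]$ and the $\mathbf Z_p$-torsion subgroups of the $W_N$ are bounded.*

Choose a free submodule $W'\subset W$ and a non-zero $g\in\Lambda_0$ with $gW\subset W'$. Since $W'[\Phi_N]=0$ and $W'_N$ is torsion-free, $g$ kills both groups. By Weierstrass preparation, the image of $g$ in $\Lambda_0/\Phi_N=\mathbf Z_p[\zeta_N]$ divides a fixed power of $p$ for $N$ large.

(3.2) *Quotients, extensions and $\Gamma$-stable submodules of negligible modules are negligible.*

The first two cases follow from right exactness. Let $0\to W'\to W\to W''\to0$ be exact with $W$ negligible, and let $V_N$ be the image of $W'_N$ in $W_N$. The kernel of $W'_N\to V_N$ is a quotient of $W''[\Phi_N]$, so it is bounded. There is an exact sequence
$$\ker(\gamma-1\mid W''_N)\longrightarrow V_N/(\gamma-1)V_N\longrightarrow W_N/(\gamma-1)W_N .$$
For $N$ large, $\gamma-1$ has finite cokernel on the finitely generated $\mathbf Z_p$-module $W''_N$, hence finite kernel. The first term is therefore bounded by (3.1), and $W'$ is negligible.

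(3.3) *The module $E(i)\otimes I$ is negligible for every $i\ge1$.*

By (3.2) we may replace $I$ by $\Lambda_0$. We have $\mathbf Z_p[\zeta_N]=\bigoplus_{p\le M\le N}O_M$, where $O_M$ is spanned by the primitive $M$-th roots of unity. So we must kill the $\gamma$-coinvariants $Q_M$ of $E(i)\otimes O_M$ by a power of $p$ independent of $M$. Each $Q_M$ is finite by the theorem above.

For all sufficiently large $M$, the element $\gamma'=\gamma^{M/p^2}$ acts trivially on $E(i)/p^2$. On $O_M$, the operator $1+\gamma'+\dots+\gamma'^{\,p-1}$ is the trace to $\mathbf Q_p(\zeta_{M/p})$, which is zero. This operator therefore acts on $Q_M/p^2Q_M$ both as $0$ and as $p$. Hence $pQ_M=p^2Q_M$, that is, $pQ_M=0$.

We now turn to the curves. The quotient of $C_{N,q}$ by $B$ is rational, and each non-trivial $q$-th root of unity occurs $N-2$ times as an eigenvalue of $B$ on $T_{N,q}$. So $1-B$ is an isogeny of $J_{N,q}$ of degree $q^{N-2}$.

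A function with $B$-invariant divisor has the form $y^ig(x)$. The relations among the classes $[\alpha]-[1]$ are therefore generated by the $q([\alpha]-[1])$ and by $\sum_\alpha([\alpha]-[1])$. Comparing orders, we see that these classes generate the kernel $J_{N,q}[1-B]$.

Put $U_{N,q}=(1-B)^{-1}T_{N,q}\subset T_{N,q}\otimes\mathbf Q_p$, so that $U_{N,q}/T_{N,q}=J_{N,q}[1-B]$. Take inverse limits over $(N,q)$, along the maps that raise $x$ and $y$ to powers of $p$. The relation $\sum_\alpha([\alpha]-[1])$ is multiplied by $N/N'$ on passing from $N$ to $N'$, so it disappears in the limit. We obtain an exact sequence
$$0\longrightarrow T\longrightarrow U\longrightarrow I\longrightarrow0,$$
in which $1-B$ is injective on $U$ and $T=(1-B)U$. In particular $T/(1-B)T\simeq I(1)$.

(3.4) *The cokernel $\mathcal C$ of $H^1_\infty(U)\to H^1_\infty(I)$ is finitely generated over $\Lambda_0$ and negligible.*

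Let $\mathcal H=H^2_\infty(T)$. By right exactness, $\mathcal H/(1-B)\mathcal H=E(1)\otimes I$. So $\mathcal H$ is finitely generated over $\Lambda$, by Nakayama's lemma. Since $\Lambda$ is noetherian, the kernels of the powers of $1-B$ on $\mathcal H$ are all equal from some exponent $\ell$ on.

The module $\mathcal C$ embeds in $\mathcal H$ and is killed by $1-B$. It therefore meets $(1-B)^\ell\mathcal H$ in $0$, and embeds in $\mathcal H/(1-B)^\ell\mathcal H$. The latter has a filtration whose graded pieces are quotients of $E(i)\otimes I$, for $1\le i\le\ell$. We conclude by (3.2) and (3.3).

**Proof of proposition 1.** Projection and corestriction to $\mathbf Q$ give a $\Gamma$-invariant map
$$\pi:\mathcal C\longrightarrow\mathrm{coker}\big(H^1(\mathbf Q,U_{N,q})\to H^1(\mathbf Q,J_{N,q}[1-B])\big).$$
The endomorphism $\Phi_N$ of $J_{N,q}$ is defined over $\mathbf Q$, so it commutes with $\pi$. It satisfies $(p-\Phi_N)\Phi_N=0$. Hence $(p-\Phi_N)\pi$ factors through $\mathcal C_N/(\gamma-1)\mathcal C_N$. By (3.4), it is killed by a constant power $p^{c_0-1}$.

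The $p$-units $1-\zeta_M$ are compatible under norms. After untwisting by $(\zeta_M)_M$, they define a class $\kappa\in H^1_\infty(\mathbf Z_p)$. Its image $\kappa_N\in H^1(\mathbf Q(\zeta_N),\mathbf Z/N)$ is the Kummer character of $1-\zeta_N$.

Let $\iota\in I$ lift the point $\delta=[\alpha]-[\alpha^\tau]$, which is killed by $\Phi_N$. Applying the preceding paragraph to $\kappa\otimes\iota\in H^1_\infty(I)$, we find that
$$p^{c_0}\,\mathrm{cor}_{\mathbf Q(\zeta_N)/\mathbf Q}(\kappa_N\otimes\delta)$$
is the image of a class $z\in H^1(\mathbf Q,U_{N,q})$. Multiplication by $q$ maps $U_{N,q}$ into $T_{N,q}$. We get a class $qz\in H^1(\mathbf Q,T_{N,q})$ whose image in $H^1(\mathbf Q,J_{N,q}[q])$ is the class just displayed.

The local Tate pairing of $qz$ with Kummer classes is a continuous homomorphism $J_{N,q}(\mathbf Q_p)\to\mathbf Z_p$. It is therefore the integral of a holomorphic differential $\omega$. Both $qz$ and the Kummer class of a rational point are unramified outside $p$, so global reciprocity gives (i).

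The divisor of $\varphi$ is $q\delta$. Hence the Weil pairing with $\delta$ sends the Kummer class of $\Delta$ to $\varphi(\Delta)$ modulo $q$-th powers ([Sc]). The projection formula now gives (ii), after possibly changing the sign of $\omega$. ∎

## 4. Hilbert symbols of rational functions

To use proposition 1 we have to evaluate $\chi$. We rely on two classical results.

**Theorem** (Artin–Hasse; see [Iw]) – *If $u$ is a principal unit of $\mathbf Q_p(\zeta_N)$, then*
$$\chi(u)\equiv\pm\frac1N\,\mathrm{Tr}\Big(\frac{\zeta_N\log u}{1-\zeta_N}\Big)\pmod N,$$
*where the sign depends only on the normalization of the symbol.*

**Theorem** (Iwasawa, Ferrero–Washington; see [W], chapter 7) – *For $N$ large, every odd Dirichlet character $\psi$ of conductor $N$ satisfies $|B_{1,\psi}|\ge1/p$.*

Let $\mathcal R$ be the $p$-adic completion of $\mathbf Z_p[x,x^{-1},(x^2-x+1)^{-1}]$. It maps onto $\mathbf Z_p[x]/(x^N-1)$. We write the image of $h\in\mathcal R[1/p]$ as $\sum_{m\in\mathbf Z/N}\hat h(m)x^m$. For a primitive $N$-th root of unity $\alpha$, put
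$$\lambda_\alpha(h)=\frac1N\,\mathrm{Tr}\Big(\frac{\zeta_N\,\big(h(\alpha)-h(\alpha^\tau)\big)}{1-\zeta_N}\Big).$$
This is a continuous linear form which vanishes on constants. We assume $N\ge p^2$.

(4.1) *Let $\beta(m)=\hat h(m)-\hat h(m/\tau)$ for $m\in(\mathbf Z/N)^\times$. If $\alpha=\zeta_N^a$, then $\lambda_\alpha(h)=\sum_m\beta(m)\{am/N\}$, where the braces denote the fractional part.*

We have $h(\alpha)-h(\alpha^\tau)=\sum\beta(m)\alpha^m$, and $\beta$ has sum zero on each class modulo $N/p$. The trace may therefore be replaced by a sum over all $\theta\neq1$ in $\mu_N$. It remains to use the identity
$$\sum_{\theta\ne1}\frac{\theta^{i+1}}{1-\theta}=i-\frac{N-1}2\qquad(0\le i<N).$$

(4.2) *Let $h\in\mathcal R$ be such that $h(x)+h(1/x)$ is constant. Assume that its reduction $R\in\mathbf F_p(x)$ has non-zero derivative and poles of order at most $L$, where $L\ge1$. If $N$ is large and $N>9L$, then $|\lambda_\alpha(h)|\ge1/p$ for some $\alpha$.*

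We first show that $\beta\not\equiv0\pmod p$. Otherwise $m\hat h(m)$ would have period $N/p$ modulo $p$, so that
$$(x^{N/p}-1)\,xR'(x)\equiv0\pmod{(x-1)^N}.$$
Then $xR'$ would vanish at $1$ to order at least $2N/3>6L$. This is impossible, since $xR'$ is non-zero and has at most $4L+2$ poles, counted with multiplicity.

Now work in the group algebra of $G=(\mathbf Z/N)^\times$, with
$$\mathbf b=\sum\beta(m)\langle m\rangle^{-1},\qquad \Theta=\sum\{a/N\}\langle a\rangle.$$
By (4.1), the $\lambda_\alpha(h)$ are the coefficients of $\Theta\mathbf b$. The element $\mathbf b$ is killed by $1+\langle-1\rangle$ and by $\sum_{i=0}^{p-1}\langle\tau\rangle^i$. The quotient of $\mathbf Z_p[G]$ by these two elements is a product of copies of $\mathbf Z_p[\zeta_{N/p}]$. The components of $\Theta$ there are numbers $B_{1,\psi}$, with $\psi$ odd of conductor $N$. By the second theorem above, $p\mathbf b\in\mathbf Z_p[G]\,\Theta\mathbf b$, which proves the assertion.

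(4.3) *For $h\in\mathcal R$ there is $h_1\in\mathcal R$ with $\sum_{\xi\in\mu_M}h(\xi x)=M\,h_1(x^M)$. If $h$ reduces to $R_0(x^M)$, then $h_1$ reduces to $R_0$.*

Indeed, $1,x,\dots,x^{M-1}$ is a basis of $\mathcal R$ over its image under $x\mapsto x^M$, as one checks modulo $p$.

## 5. Divisors in $p$-adic discs

We use two elementary estimates. First, the binomial series $(1+u)^{1/M}$ converges for $|u|\le1/(pM)$, and its distance from $1$ is $M|u|$. Second:

(5.1) *If $|t|\le p^{-1/L}$, then $|(1+t)^M-1|$ is at most $L/M$, and also at most $\max(p^{-1},p^{-M/L})$.*

Indeed, if $p^l$ exactly divides $m$, then $\binom Mm t^m$ has absolute value at most $(p^l/M)\,p^{-p^l/L}$.

Assume that $L\ge1$ and $N\ge pqL$. For $b=0,\infty,\eta,\eta^{-1}$, let $t_b$ be $x$, $1/x$, $x/\eta-1$, $\eta x-1$ respectively, and let $r_b=p^{-1/L}$. By the estimates above, the covering $x:C_{N,q}\to\mathbf P^1$ splits over the closed disc $|t_b|\le r_b$. Let $\mathbf D_b\subset C_{N,q}$ be the open disc $|t_b|<r_b$ on the sheet that contains the image of the base point.

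For $b=1$, put $t_1=y$ and $r_1=1/N$. Let $\mathbf D_1$ be the disc given by $|y|<r_1$ and $x=(1-y^q)^{1/N}$. This parametrization also extends to the closed disc, and there $|x-1|\le N^{-2}$.

Let $\Delta=\sum n_PP$ be a $\mathbf Q_p$-rational divisor supported in these discs, of degree $0$ on each. Put
$$h_{b,m}=\frac1m\sum_{P\in\mathbf D_b}n_P\,t_b(P)^m\quad(m\ge1),$$
and define $h_\Delta\in\mathcal R[1/p]$ by
$$h_\Delta=-\sum_{b\ne1}\sum_{m\ge1}h_{b,m}\,t_b^{-m}=\sum_{b\ne1}\sum_{P\in\mathbf D_b}n_P\log\Big(1-\frac{t_b(P)}{t_b}\Big).$$

(5.2) *For $\varphi=(x-\alpha)/(x-\alpha^\tau)$, we have $\chi(\varphi(\Delta))\equiv\pm\lambda_\alpha(h_\Delta)\pmod N$.*

The part of $\Delta$ in $\mathbf D_1$ contributes to $\varphi(\Delta)$ a factor congruent to $1$ modulo $pN$, which is an $N$-th power. The rest contributes a principal unit with logarithm $h_\Delta(\alpha)-h_\Delta(\alpha^\tau)$. Now apply the Artin–Hasse formula.

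The congruence (5.2) says nothing when $h_\Delta$ is very small. For rational divisors, proposition 1 turns it into an estimate that is valid at every scale.

**Proposition 2.** – *Let $N$ be large and let $\Delta$ be as above. Assume that $\Delta$ is $\mathbf Q$-rational and that, for some $H>0$, we have $|h_{b,m}|\le H\,r_b^m$ for all $b$ and $m$. Then $|\lambda_\alpha(h_\Delta)|\le p^{c_0+2}H/q$ for every $\alpha$.*

**Proof.** Choose $s\in p^{\mathbf Z}$ with $p^{-2}<|s|H\le p^{-1}$. We approximate $s\Delta$ by actual divisors. For $m\ge1$, the coefficient of $u^m$ in
$$\exp\Big(-s\sum_{m\ge1}h_{b,m}u^m\Big)$$
has absolute value at most $r_b^m/p$. The truncation of this series in degree $d$ therefore has the form $\prod_j(1-t_b(P_{b,j})u)$, with $P_{b,j}\in\mathbf D_b$.

Let $\Delta_d=\sum_{b,j}(P_{b,j}-P_b)$, where $P_b$ is the centre of $\mathbf D_b$. This divisor is $\mathbf Q_p$-rational. Its coefficients $h_{b,m}(\Delta_d)$ are equal to $sh_{b,m}$ for $m\le d$, and have absolute value at most $r_b^m/p$ for all $m$. In particular $h_{\Delta_d}$ tends to $sh_\Delta$.

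Let $\omega$ be given by proposition 1. On the closed disc of index $b$ it has an expansion $\sum_{m\ge1}a_{b,m}t_b^{m-1}dt_b$, with $|a_{b,m}|r_b^m\to0$. Abelian integrals within an open disc are computed term by term ([KRZ], §3). Hence
$$\int_{\Delta_d}\omega=\sum_{b,m}a_{b,m}h_{b,m}(\Delta_d)\ \longrightarrow\ s\sum_{b,m}a_{b,m}h_{b,m}=s\int_\Delta\omega=0 .$$
Apply proposition 1.(ii) and (5.2) to $\Delta_d$ and let $d$ tend to infinity. We get $p^{c_0}s\lambda_\alpha(h_\Delta)\in q\mathbf Z_p$. ∎

## 6. Proof of the theorems

We begin with theorem 2. Fix $q=p^{c_0+6}$. Let $P=(X:Y:Z)$ be the given point, and consider its $n$ images in $F_N(\overline{\mathbf Q}_p)$. The constant $c$ will be taken sufficiently small.

*Step 1: lowering the exponent.* Scale one of these images so that its largest coordinate is a unit. At most one coordinate is then a non-unit.

Suppose that $X$ is a non-unit. Then $|X|\le p^{-1/e}$. Since $N/e\ge\log_pN+1$, the series $(1+(X/Z)^N)^{1/N}$ converges in the corresponding completion of $K$, to a number congruent to $1$ modulo $p$. The ratio of $-Y/Z$ to this number is an $N$-th root of unity in that completion. Hence $(-Y/Z)^w\equiv1\pmod p$.

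Replace $P$ by $(X^w:Y^w:Z^w)$ and $N$ by $N/w$. This does not change $(X^N:Y^N:Z^N)$. For the new $N$, put
$$k=\log_pN,\qquad \varepsilon=2e/w,\qquad L=4n+8\varepsilon k .$$
We have $\varepsilon\ge1$, because the ramification index of $\mathbf Q_p(\zeta_w)$ is at most $e$. The hypothesis gives $L\le16cN$. So we may assume that $N/L$ exceeds any given constant, and in particular that $N\ge pqL$.

Let $D$ be the sum of the $n$ images of the new point. It is a $\mathbf Q$-rational divisor. Let $\mathbf B_X\subset F_N$ be defined by
$$|X|\le p^{-1/\varepsilon}|Z|,\qquad |Y+Z|\le|pZ| .$$
This is a closed disc with coordinate $X/Z$. Define $\mathbf B_Y$ and $\mathbf B_Z$ in the same way. The group $S_3$ permutes these three discs, and they contain all points of $D$ that have a non-unit coordinate.

At any other point of $D$, the second bound in (5.1) shows that each coordinate is within $p^{-1/\varepsilon}$ of a root of unity of order prime to $p$. By the first bound, the $N$-th powers of these three roots of unity have a sum of absolute value at most $\varepsilon/N$. We now use:

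**Theorem** (Tate–Voloch, [TV]) – *The $p$-adic absolute values of the non-zero sums of three roots of unity have a positive lower bound.*

The sum is therefore zero. It follows that $p\ne3$ and that the point is congruent to one of the base points $(1:\rho:\rho^2)$. Its $y$-coordinate on $C_{N,q}$ is congruent modulo $p$ to that of the base point, again by (5.1).

Thus $D$ maps into the five discs $\mathbf D_b$ of §5. The points that map to $\mathbf D_1$ are those of $\mathbf B_Y$, and the others satisfy $|t_b|\le p^{-1/\varepsilon}$.

*Step 2: the discs $\mathbf D_\eta$ and $\mathbf D_{\eta^{-1}}$ receive the same number of points.* Call these numbers $n_+$ and $n_-$. If $p\equiv2\pmod3$, the two discs are conjugate over $\mathbf Q_p$ and there is nothing to prove. So assume that $p\equiv1\pmod3$.

Let $f\in\mathbf Z[x]$ be the primitive polynomial whose roots are the $x(Q)^{N/p}$, for $Q$ in $D$. Let $\mathfrak g$ be the fractional ideal $(X,Y,Z)$ of $K$. The ideals $(X^{N/p}+\xi Z^{N/p})\,\mathfrak g^{-N/p}$, for $\xi\in\mu_p$, are integral and pairwise coprime away from $p$. Their product is $(Y\mathfrak g^{-1})^N$, so each of them is an $N$-th power away from $p$. Taking norms and using Gauss' lemma, we see that the same holds for the ideal $(f(\zeta_p))$ of $\mathbf Z[\zeta_p]$.

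Let $h_p$ be the class number of $\mathbf Q(\zeta_p)$. The quotient of a $p$-unit of this field by its complex conjugate is a root of unity. Hence $(f(\zeta_p)/f(\zeta_p^{-1}))^{h_p}$ is a root of unity times an $N$-th power, and
$$\Big|\log\frac{f(\zeta_p)}{f(\zeta_p^{-1})}\Big|\le\frac{c_1}N$$
for a constant $c_1$.

We now compute the same logarithm locally. The product of the factors $1-t_b(Q)/t_b$, over the points $Q$ of $D$ outside $\mathbf B_Y$, lies in $1+p\mathcal R$. Applying (4.3) to its logarithm, with $M=N/p$, we find
$$f(x)=a\,x^j(x-\eta)^{n_+}(x-\eta^{-1})^{n_-}\,g(x)\prod_{Q\in\mathbf B_Y}\big(x-x(Q)^{N/p}\big),$$
where $a$ is a scalar and $g\in1+N\mathcal R$. For $Q\in\mathbf B_Y$ we have $|x(Q)^{N/p}-1|\le p^{1-N/\varepsilon}\le1/(pN)$. Therefore
$$\log\frac{f(\zeta_p)}{f(\zeta_p^{-1})}\equiv(n_+-n_-)\log\frac{\zeta_p-\eta}{\zeta_p-\eta^{-1}}\pmod N .$$
The last logarithm is a non-zero constant: its argument is a $p$-adic unit of complex absolute value different from $1$, hence not a root of unity. So $n_+-n_-$ is divisible by $N/c_2$, for a constant power $c_2$ of $p$. Since $n<N/c_2$, we get $n_+=n_-$.

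*Step 3: choosing a transposition.* For a divisor $\sum n_QQ$ of degree $0$ in one of the discs $\mathbf B_X$, $\mathbf B_Y$, $\mathbf B_Z$, put
$$\Big\|\sum n_QQ\Big\|=\sup_g\Big|\sum n_Q\,g(Q)\Big|,$$
where $g$ runs over the analytic functions bounded by $1$ on the disc. This is an ultrametric norm, invariant under $S_3$. Let $t$ be a coordinate that identifies the disc with $|t|\le p^{-1/\varepsilon}$, and let $s_m=\sum n_Q\,t(Q)^m$. Then the norm equals $\sup_{m\ge1}|s_m|\,p^{m/\varepsilon}$.

Let $D_X$, $D_Y$, $D_Z$ be the parts of $D$ in the three discs, each reduced to degree $0$ by subtracting a multiple of the base point. Let $\sigma_X$, $\sigma_Y$, $\sigma_Z$ be the transpositions fixing $X$, $Y$, $Z$. Put
$$\delta_X=\|D_Z-\sigma_XD_Y\|,\qquad\delta_Y=\|D_X-\sigma_YD_Z\|,\qquad\delta_Z=\|D_Y-\sigma_ZD_X\|.$$
After renaming the coordinates, assume that $\delta_Y$ is the largest. Since $\sigma_Z\sigma_Y\sigma_X=\sigma_Y$, the ultrametric inequality gives
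$$\|D_Y-\sigma_YD_Y\|\le\delta_Y.\tag{6.1}$$

Add multiples of the three rational base points to $D-\sigma_YD$, so as to obtain degree $0$ on each of $\mathbf B_X$, $\mathbf B_Y$, $\mathbf B_Z$. Let $\Delta$ be the image of the resulting divisor on $C_{N,q}$. It is $\mathbf Q$-rational and, by step 2, has degree $0$ on every $\mathbf D_b$. Put $h=h_\Delta$. Since $\sigma_Y$ changes $x$ into $1/x$, the function $h(x)+h(1/x)$ is constant.

*Step 4: we have $h=0$.* Suppose not. Let
$$H=\max_{b\ne1,\ m\ge1}|h_{b,m}|=|p^\nu|,$$
where $\nu$ is an integer because the $h_{b,m}$ lie in an unramified extension of $\mathbf Q_p$.

For $b\ne1$, the power sums $s_m=mh_{b,m}$ involve at most $2n$ non-zero numbers, of absolute value at most $p^{-1/\varepsilon}$. The linear recurrence that they satisfy shows that $|s_m|p^{m/\varepsilon}$ attains its maximum at some $m\le2n$. Since $|s_m|\le H$, we obtain
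$$|s_m|\le H\,p^{-(m-2n)/\varepsilon}\qquad(m\ge1).$$
In particular $\delta_Y\le Hp^{2n/\varepsilon}$. By (6.1), the same bound for $|s_m|$ holds for the power sums of $-Y/Z$ on $D_Y-\sigma_YD_Y$.

Let $m>L$. Then $m-2n\ge m/2$. Writing $m=4\varepsilon u$, we have $u\ge2k$, hence $m\le Nu\le p^u$. So, in all five discs,
$$m\,|s_m|\le H\,p^{-m/(4\varepsilon)}\qquad(m>L).\tag{6.2}$$
Since $|1/m|\le m$, it follows that
$$|h_{b,m}|\le pH\,p^{-m/L}\qquad(b\ne1,\ m\ge1).\tag{6.3}$$

The reduction $R$ of $p^{-\nu}h\in\mathcal R$ is therefore a non-constant rational function with poles of order at most $L$. Write $R(x)=R_0(x^M)$ with $R_0'\ne0$; then $M\le L$. Put
$$N_0=N/M,\qquad L_0=L/M,\qquad H_0=H/M .$$
Let $\Delta_0$ be the image of $\Delta$ on $C_{N_0,q}$ under $(x,y)\mapsto(x^M,y)$. We have $L_0\ge1$ and $N_0/L_0=N/L$, and $\Delta_0$ is supported in the discs of §5 for these parameters.

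Up to an additive constant, $h_{\Delta_0}(x^M)=\sum_{\xi\in\mu_M}h(\xi x)$. By (4.3) and (4.2), there is a primitive $N_0$-th root of unity $\alpha$ with
$$|\lambda_\alpha(h_{\Delta_0})|\ge H_0/p.\tag{6.4}$$

We now check that the coefficients $h^0_{b,m}$ of $\Delta_0$ satisfy the hypothesis of proposition 2, with $p^2H_0$ in place of $H$.

• For $b=0$ or $\infty$, we have $h^0_{b,m}=Mh_{b,mM}$, and (6.3) applies.

• For $b=\eta^{\pm1}$, write $t=t_b$. The coordinate of the image disc, of index $b^M$, is $t_0=(1+t)^M-1$. Expand $t_0^m/m=\sum_{l}a_lt^l/l$. Then
$$h^0_{b^M,m}=\sum_l a_lh_{b,l},\qquad\sum_l a_lt^{l-1}=M(1+t)^{M-1}t_0^{m-1}.$$
By (5.1), $|t_0|\le p^{-1/L_0}$ on the disc $|t|\le p^{-1/L}$. Hence $|a_l|\,p^{-(l-1)/L}\le M^{-1}p^{-(m-1)/L_0}$. With (6.3), this gives $|h^0_{b^M,m}|\le p^2H_0\,p^{-m/L_0}$.

• For $b=1$, we have $h^0_{1,m}=s_{mN/q}/m$, where $s_j$ denotes the power sums of $-Y/Z$ on $D_Y-\sigma_YD_Y$. Since $N/q>L\ge8\varepsilon k$, inequality (6.2) gives $|h^0_{1,m}|\le HN^{-2m}\le H_0N_0^{-m}$.

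Proposition 2 now yields
$$|\lambda_\alpha(h_{\Delta_0})|\le p^{c_0+4}H_0/q=H_0/p^2 ,$$
which contradicts (6.4).

*Step 5: conclusion.* Since $h=0$, all the $h_{b,m}$ with $b\ne1$ vanish. In particular $\delta_Y=0$, and $D_Y=\sigma_YD_Y$ by (6.1). So the set of values of $x$ on $D$ is stable under $x\mapsto1/x$. As $x$ determines $(X^N:Y^N:Z^N)$, the set of conjugates of this point is stable under $\sigma_Y$.

Since $\delta_Y$ was the largest of the three numbers, we also have $\delta_X=\delta_Z=0$. Steps 3 and 4 therefore apply to the other two transpositions as well. This proves theorem 2. ∎

**Proof of theorem 1.** We always have $w\le2e\le2n$. In case (ii) we have $w\le p$, and in case (iii) we have $w=e=1$. So in each case the hypothesis of theorem 2 holds, once $c$ is small enough. We may also assume that $n<N$.

Let $(X:Y:Z)\in F_N(K)$ with $XYZ\ne0$, and put $Q=(X^N:Y^N:Z^N)$. The coordinates of $Q$ have sum zero. If a transposition fixes $Q$, then $Q$ is a permutation of $(1:1:-2)$. Then $2$ is an $N$-th power in $K$, which is impossible since $n<N$.

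If the stabilizer of $Q$ in $S_3$ is trivial, then by theorem 2 the six points $\sigma Q$ are distinct conjugates of $Q$. All of them are defined over $\mathbf Q(Q)$. They give a group of automorphisms of this subfield of $K$ isomorphic to $S_3$, which is excluded.

So a $3$-cycle fixes $Q$. Then $Q=(1:\rho:\rho^2)$, and the point is trivial. ∎

## 7. Remarks

• Theorem 1 carries over to the equation $X^d+Y^d=Z^d$ for every multiple $d$ of $N$, with the same bounds on $n$.

• We have no explicit value for $c$. The constant $c_0$ depends on the structure of the module $\mathcal H$, and in particular on the integer $\ell$ in (3.4). If $p$ is regular, then $E=0$, there is no obstruction to lifting, and one may take $c_0=0$.

• The question of [DK] is not settled completely. The proof needs a precision $q$ larger than $p^{c_0}$, so it says nothing for $N=p$.

• The symmetric points allowed by theorem 2 are not excluded. The forms $\lambda_\alpha$ vanish on functions invariant under $x\mapsto1/x$, so they cannot detect an $S_3$-invariant divisor. The section of $F_N$ by the line $X+Y+Z=0$, which supplies the points of low degree exhibited in [DK], is such a divisor. To treat these points by the present method, one would have to compute the classes $z$ of §3 beyond their leading term in $1-B$.
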